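# The H₃⁺ model on the disk and Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $H_3^+$ Wess–Zumino–Witten model on the disk with AdS₂ boundary conditions, at every level $k>3$, from bulk and boundary Gaussian multiplicative chaos. We prove the formula of Lee–Ooguri–Park and Ponsot–Schomerus–Teschner for its one-point function. We also prove the formula of Hosomichi–Ribault expressing its correlation functions through boundary Liouville theory, including the case where the boundary condition changes. The main step is to establish the $\mathfrak{sl}_2(\mathbb R)$ Ward identities and the Knizhnik–Zamolodchikov equations. The Ward identities determine the bulk-boundary structure constant and, through a hypergeometric equation, the boundary three-point function. Finally we show that an operator separating two boundary conditions $r,r'$ has monodromy $e^{(k-2)(r-r')}$ in the target.

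## 1. Introduction and main results

The $H_3^+$ model is the Wess–Zumino–Witten model whose target is the hyperbolic space $SL_2(\mathbb C)/SU(2)$. It describes strings in Euclidean AdS₃ and is, with Liouville conformal field theory (LCFT), a basic example of a conformal field theory with continuous spectrum. Its path integral was studied by Gawędzki [Ga] and its structure constants on the sphere were found by Teschner [Te]. Ribault–Teschner [RT] and Hikida–Schomerus [HS] then related its correlation functions to those of LCFT.

In mathematics, LCFT was built from Gaussian multiplicative chaos (GMC) in [DKRV, HRV], and its structure constants were computed in [KRV2, Re, ARS, ARSZ]. Guillarmou–Kupiainen–Rhodes [GKR] recently constructed the $H_3^+$ model on closed surfaces and proved the correspondence with LCFT in that setting.

For surfaces with boundary, to our knowledge only predictions were available. The boundary conditions of interest are the AdS₂ branes, for which the boundary is mapped to the surface at signed distance $r$ from a hyperbolic plane. The one-point function was predicted in [LOP, PST]. Hosomichi and Ribault [HR] proposed a formula for all correlation functions on the disk. They derived it from bootstrap axioms and an additional continuity assumption, and left as a conjecture the case where $r$ changes along the boundary. Fateev and Ribault [FR] later gave a formal path integral derivation. We define the model probabilistically and prove these predictions.

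We now describe the setting. Fix $\gamma\in(0,2)$ and put $\kappa=k-2=4/\gamma^2$ and $Q=\frac\gamma2+\frac2\gamma$. We represent the disk by the upper half-plane $\mathbb H$. Let $X$ be the free boundary Gaussian free field, extended by $X(\bar y)=X(y)$. With $|y|_+=\max(|y|,1)$,
$$\mathbb E[X(y)X(y')]=-\ln|y-y'|-\ln|y-\bar y'|+2\ln|y|_++2\ln|y'|_+ .$$
If $\phi$ is $X$ plus a function with logarithmic singularities and $\phi_\epsilon$ is its circle average, its area and length measures are
$$A=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon(y)}d^2y\ \text{ on }\mathbb H,\qquad L=\lim_{\epsilon\to0}\epsilon^{\gamma^2/4}e^{\frac\gamma2\phi_\epsilon(y)}dy\ \text{ on }\mathbb R .$$

Take $N\ge2$ distinct points $z_1,\dots,z_N\in\mathbb C$ forming a set stable under conjugation, and write $\bar z_a=z_{\bar a}$. A conjugate pair is a bulk insertion and a real point is a boundary insertion. There is one more boundary insertion at $\infty$. The insertions carry real weights $h_a=h_{\bar a}$ and $h_\infty$; the spin used in physics is $j=-h$. Let $r:\mathbb R\to\mathbb R$ be constant between consecutive boundary insertions. Set
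$$p=h_\infty+\sum_{a=1}^N(h_a-1),\qquad \lambda=\frac{\sinh r}{\sqrt{\sin(\pi/\kappa)}},\qquad \Delta_h=-\frac{h(h-1)}{\kappa},$$
$$\phi(y)=X(y)+\gamma\sum_{a=1}^N(h_a-1)\ln|y-z_a|-\gamma p\ln|y|_+ .\tag{1.1}$$

Given $\phi$, let $W$ be a complex white noise on $\mathbb H$ with $\mathbb E|W(B)|^2=A(B)$ and $\mathbb E[W(B)^2]=0$. Extend it to $\mathbb C$ by $W(\bar B)=\overline{W(B)}$, and set $A(\bar B)=A(B)$. With $\omega_a(y)=1/(y-z_a)$, define
$$v_a=\int_{\mathbb R}\omega_a\,\lambda\,dL+\int_{\mathbb C}\omega_a\,dW .\tag{1.2}$$
The vector $v$ lies in the real $N$-dimensional space $E=\{x\in\mathbb C^N:x_{\bar a}=\bar x_a\}$. Put $\mathbf 1=(1,\dots,1)$ and $E^*=E\setminus\mathbb R\mathbf 1$. For $x_\infty\in\mathbb R$, the correlation function is the density defined by
$$\Phi(x,x_\infty|z)\,dx=Z\int_0^\infty\frac{dt}{t^{1+p}}\,\mathbb P(x_\infty\mathbf 1+tv\in dx),\qquad Z=\prod_{a<b}|z_a-z_b|^{-\frac2\kappa(h_a-1)(h_b-1)} .\tag{1.3}$$
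If $h_\infty=1$ and $r$ does not jump at $\infty$, then $\infty$ is an ordinary boundary point and we set $\Phi(x|z)=\int\Phi(x,x_\infty|z)\,dx_\infty$.

Here is the motivation for this definition. In upper half-space coordinates $(u,e^\varphi)$ the action is $\frac k\pi\int(|\partial\varphi|^2+e^{-2\varphi}|\bar\partial u|^2)$, and the brane is $\operatorname{Im}u=e^\varphi\sinh r$. Given $\varphi$, the derivative $\bar\partial u$ is a white noise with intensity proportional to $e^{2\varphi}$, and $\operatorname{Im}u$ is prescribed on $\mathbb R$. With $\varphi=\frac\gamma2\phi+\ln t$ this gives $u(z_a)=x_\infty+tv_a$. The renormalization of the parameters follows [Ga, FR, GKR].

Let $p_a=2h_a-1$ for boundary insertions, including $\infty$, and $p_a=2(2h_a-1)$ for bulk insertions. We always assume
$$h_1,\dots,h_N,h_\infty>\tfrac12,\qquad p<p_*:=\min(\kappa,p_1,\dots,p_N),\qquad p<p_\infty\ \text{ or }\ h_\infty=1 .\tag{1.4}$$
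Note that $p>1-N$. We check in Appendix A.2 that (1.2) then converges and that $\Phi$ is locally integrable on $E^*$.

**Theorem 1.1.** *For one bulk insertion of weight $\frac12<h<\frac{k-1}2$ and constant $r$,*
$$\Phi(x|z)=2\left(\frac{\pi\,\Gamma(1/\kappa)}{\Gamma(1-1/\kappa)}\right)^{h-\frac12}\Gamma\Big(1-\frac{2h-1}{\kappa}\Big)\,\frac{e^{(2h-1)\,r\operatorname{sgn}\operatorname{Im}x}}{|x-\bar x|^{2h}\,|z-\bar z|^{2\Delta_h}} .$$

This is the formula of [LOP, PST], see [HR, (2.33)], up to a normalization of the form $c_1c_2^h$.

Next we recall the Liouville correlation functions of [HRV]. Take real weights $\alpha_\zeta=\alpha_{\bar\zeta}<Q$, for $\zeta\in\mathbb C\cup\{\infty\}$, finitely many of them non-zero, such that $s=\frac12\sum_\zeta\alpha_\zeta-Q>0$. Let $A',L'$ be the measures of $X-\sum_{\zeta\neq\infty}\alpha_\zeta\ln|\cdot-\zeta|+2s\ln|\cdot|_+$. Let $Z_L=\prod|\zeta-\zeta'|^{-\alpha_\zeta\alpha_{\zeta'}/2}$, the product running over unordered pairs of finite points. Then
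$$\langle\alpha\rangle_{\mu_B}=Z_L\int_{\mathbb R}dc\,e^{sc}\,\mathbb E\Big[\exp\Big(-e^{\gamma c}A'(\mathbb H)-e^{\frac{\gamma c}2}\int\mu_B\,dL'\Big)\Big].$$
For $\mu\in E$ we write $\mu\cdot x=\sum\mu_ax_a\in\mathbb R$ and $\beta=\beta_\mu=\sum\mu_a\omega_a$.

**Theorem 1.2.** *Let $p<0$. The Fourier transform $\hat\Phi(\mu)=\int e^{i\mu\cdot x}\Phi(x,0|z)\,dx$, taken as a tempered distribution, is a function that is continuous on $E\setminus\{0\}$. For $\mu\ne0$ let $U$ be the leading coefficient of $\beta$ at infinity, and set*
$$\alpha_\zeta=\gamma(1-h_\zeta)-\tfrac2\gamma\operatorname{ord}_\zeta(\beta\,dy),\qquad \mu_B=-i\lambda\operatorname{sgn}\beta,$$
*where $h_\zeta=1$ away from the insertions. Then*
$$\hat\Phi(\mu)=\frac\gamma2\,|U|^p\,\frac Z{Z_L}\,\langle\alpha\rangle_{\mu_B}.\tag{1.5}$$
*If no $\mu_a$ vanishes and the finite zeros $y_i$ of $\beta$ are simple, then*
$$|U|^p\frac Z{Z_L}=|U|^{h_\infty}\prod_a|\mu_a|^{h_a-1}\left|\frac{\prod_{a<b}(z_a-z_b)\prod_{i<j}(y_i-y_j)}{\prod_{a,i}(z_a-y_i)}\right|^{\kappa/2}.\tag{1.6}$$

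When $\infty$ is an ordinary point, integration over $x_\infty$ imposes $\sum\mu_a=0$, and we obtain the formula of [HR] up to the normalization of the fields. The continuity statement contains their continuity assumption, which concerns the collision of two zeros of $\beta$.

**Corollary 1.3.** *Let $N=2$ and $p<0$.*

*(i) Let $z=(i,-i)$, with weight $h$. For $\pm\operatorname{Im}x>0$,*
$$\Phi(x,x_\infty|z)=C_\pm|x-\bar x|^{h_\infty-2h}|x-x_\infty|^{-2h_\infty},$$
*where the real constants $C_\pm$ are determined by*
$$e^{-\frac{i\pi p}2}C_++e^{\frac{i\pi p}2}C_-=\frac{\gamma\,2^{1+\frac\kappa2-h_\infty}\,\Gamma(h_\infty)}{\sqrt\pi\,\Gamma(h_\infty-\frac12)\,\Gamma(-p)}\,\langle\alpha\rangle_{-i\lambda},$$
*with $\alpha_{\pm i}=\gamma(1-h)+\frac2\gamma$ and $\alpha_\infty=\gamma(1-h_\infty)$.*

*(ii) Let $z=(0,1)$ and $\mu_\infty=-\mu_1-\mu_2$. Label $\{1,2,\infty\}=\{a,b,c\}$ so that $\mu_a,\mu_b$ have the same sign $\varepsilon$. Then*
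$$\hat\Phi(\mu)=|\mu_c|^p\Big(H_{ac}\,\mathcal F_{ac}(|\mu_a/\mu_c|)+H_{bc}\,\mathcal F_{bc}(|\mu_b/\mu_c|)\Big),$$
$$\mathcal F_{ac}(\zeta)=\zeta^{p_a}\,\frac{{}_2F_1(p_a-p,\,p_a+p_c-p;\,1+p_a;\,\zeta)}{{}_2F_1(p_a-p,\,p_a+p_c-p;\,1+p_a;\,1)} .$$
*Here $H_{ac}$ is the value of (1.5) at $(\mu_a,\mu_b,\mu_c)=(\varepsilon,0,-\varepsilon)$, which is $\frac\gamma2$ times a Liouville boundary three-point constant.*

The Liouville constants appearing here were computed in [ARSZ] for positive $\mu_B$. They are holomorphic in $\operatorname{Re}\mu_B>0$ and continuous up to the imaginary axis, so the values we need are known. In physics these two correlation functions were treated in [HR] and [Ri].

### 1.1. Strategy of the proof

Theorem 1.2 follows by integrating out $W$, which is the idea of [HS, FR], made rigorous for closed surfaces in [GKR]. The main difficulty is the non-abelian symmetry, since (1.3) is visibly covariant only under affine maps of $x$. Set
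$$D_a^-=\partial_{x_a},\qquad D_a^0=x_a\partial_{x_a}+h_a,\qquad D_a^+=x_a^2\partial_{x_a}+2h_ax_a,$$
and $\Omega_{ab}=D_a^+D_b^-+D_a^-D_b^+-2D_a^0D_b^0$. Derivatives in non-real variables are Wirtinger derivatives.

**Theorem 1.4.** *In the sense of distributions, for $x\in E^*$, the function $\Phi(x,x_\infty|z)$ satisfies the Ward identities and the Knizhnik–Zamolodchikov (KZ) equations*
$$\sum_{a\in\{1,\dots,N,\infty\}}D_a^{\bullet}\Phi=0\quad(\bullet=-,0,+),\qquad \kappa\,\partial_{z_a}\Phi=\sum_{b\le N,\ b\ne a}\frac{\Omega_{ab}\Phi}{z_a-z_b}.\tag{1.7}$$
*If there are only bulk insertions, then for all $g_1,g_2\in PSL_2(\mathbb R)$,*
$$\Phi(x|z)=\prod_{a=1}^N|g_1'(x_a)|^{h_a}|g_2'(z_a)|^{\Delta_{h_a}}\;\Phi(g_1x|g_2z).\tag{1.8}$$

We prove this in Section 3 by an integration by parts followed by a symmetrization, the method used for the BPZ equations in [KRV1] and [RZ, Section 3]. The area and length measures combine into a single complex measure, for which the bulk and boundary terms match. The error terms are quadratic in the GMC measures, which need not have the corresponding moments. We control them using the smoothing produced by $W$. Section 2 derives the exact formulas.

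### 1.2. Changes of boundary condition and the universal cover

The Ward identities only give covariance along paths of Möbius maps that keep every variable finite. The next result describes what happens when a boundary variable passes through infinity.

**Theorem 1.5.** *Let $\frac12<h_\infty<1$, and let $r_\pm$ be the values of $r$ near $\pm\infty$. The two limits below exist as non-zero Radon measures on $E^*$, and*
$$\lim_{x_\infty\to-\infty}|x_\infty|^{2h_\infty}\Phi(x,x_\infty|z)=e^{(k-2)(r_+-r_-)}\lim_{x_\infty\to+\infty}|x_\infty|^{2h_\infty}\Phi(x,x_\infty|z).$$

Covariance under $PSL_2(\mathbb R)$ would force the two limits to agree. So when $r_+\neq r_-$ one must pass to the universal cover, as predicted in [HR] from the boundary two-point function. The proof is in Appendix A.4.

### 1.3. Another application and further questions

When all weights equal $1$, the field (1.1) does not depend on $z$. Then $\Phi(x|z)$ gives the finite-dimensional marginals of the random map $u(z)=x_\infty+tv(z)$, $z\in\mathbb H$, under $dx_\infty\,t^{-2}dt\,\mathbb P$. By (1.8) these marginals are invariant under $u\mapsto g_1\circ u\circ g_2$.

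All our results concern real weights satisfying (1.4). We do not treat the continuation of general correlation functions to $h\in\frac12+i\mathbb R$, or their factorization into conformal blocks.

## 2. The exact formulas

In this section we assume Theorem 1.4.

### 2.1. The relation with Liouville theory

Since $\beta(\bar y)=\overline{\beta(y)}$, we have
$$\mathbb E[e^{i\mu\cdot v}\mid\phi]=e^{-S(\mu)},\qquad S(\mu)=\int_{\mathbb H}|\beta|^2dA-i\int_{\mathbb R}\lambda\beta\,dL .$$
By Lemma A.3, $\operatorname{Re}S\ge\Lambda|\mu|^2$, where $\Lambda$ has all negative moments. For $p<0$ the integral $\int t^{-1-p}\,\mathbb E|e^{-S(t\mu)}|\,dt$ is therefore at most $C|\mu|^p$, which is locally integrable. Fubini's theorem gives
$$\hat\Phi(\mu)=Z\int_0^\infty t^{-1-p}\,\mathbb E[e^{-S(t\mu)}]\,dt,\tag{2.1}$$
and continuity follows by dominated convergence.

The orders of $\beta\,dy$ add up to $-2$, so the weights of Theorem 1.2 have $s=-\gamma p/2$. The Liouville field is then $\phi+\frac2\gamma\ln|\beta/U|$, whence $A'=|\beta/U|^2A$ and $L'=|\beta/U|L$. Substituting $t|U|=e^{\gamma c/2}$ in (2.1) gives (1.5).

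In the generic case put $w_a=1-h_a$. Then
$$\frac Z{Z_L}=\prod_{a<b}|z_a-z_b|^{w_a+w_b+\frac\kappa2}\prod_{i<j}|y_i-y_j|^{\frac\kappa2}\prod_{a,i}|z_a-y_i|^{-w_a-\frac\kappa2}.$$
Now (1.6) follows from $\mu_a=U\prod_i(z_a-y_i)/\prod_{b\ne a}(z_a-z_b)$ and $p+\sum w_a=h_\infty$. This proves Theorem 1.2. ∎

### 2.2. The one-point function

By (1.8) we may take $z=i$. Here $p=2h-1$, and (1.3) gives, for $\pm\operatorname{Im}x>0$,
$$\Phi(x|i)=2^{-2(h-1)^2/\kappa}\,|\operatorname{Im}x|^{-2h}\;\mathbb E[(\operatorname{Im}v_1)_\pm^p].\tag{2.2}$$
We have $\operatorname{Im}v_1=\mu^0\cdot v$ with $\mu^0=(\frac1{2i},-\frac1{2i})$, for which $\beta=1/(1+y^2)$. Thus $\operatorname{Im}v_1=\lambda L'+\sqrt{2A'}\,\mathcal G$, where $\mathcal G$ is an independent standard Gaussian and $A',L'$ are as in Theorem A.1. By that theorem,
$$\mathbb E[(\operatorname{Im}v_1)_\pm^p]=\mathbb E[L'^p]\,\sin(\pi/\kappa)^{-p/2}\,\mathbb E[(\sinh r+T)^p_\pm],\tag{2.3}$$
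where $T$ has density $\frac{\Gamma(p+1/2)}{\sqrt\pi\,\Gamma(p)}(1+T^2)^{-p-1/2}$.

Putting $T=\sinh\vartheta$, the last expectation for the sign $+$ is proportional to $\int\varphi_+^p\,d\vartheta$, where $\varphi=(\sinh r+\sinh\vartheta)/\cosh^2\vartheta$. For $u>0$ the set $\{\varphi>u\}$ is empty unless $u<e^r/2$. In that case it is the interval corresponding to the two roots $T_1,T_2$ of $u(1+T^2)=T+\sinh r$, and its length $l$ satisfies
$$\cosh l=\sqrt{(1+T_1^2)(1+T_2^2)}-T_1T_2=\frac{\cosh r}u-1+\frac{\sinh r}u=\frac{e^r}u-1 .$$
Hence the integral is $e^{pr}$ times its value at $r=0$, which is a Beta integral. The duplication formula and the symmetry of $T$ give
$$\mathbb E[(\sinh r+T)_\pm^p]=2^{-p}e^{\pm pr}.$$
Insert this and (A.1) in (2.2) and (2.3), and use $\sin(\pi/\kappa)\Gamma(1/\kappa)\Gamma(1-1/\kappa)=\pi$. The powers of $2$ depending on $\kappa$ combine into $2^{-2\Delta_h}$, and Theorem 1.1 follows. ∎

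### 2.3. The two other structure constants

We prove Corollary 1.3. In both cases $-\frac12<p<0$.

◇ *The bulk-boundary function.* On each component of $(\mathbb C\setminus\mathbb R)\times\mathbb R$ the three vector fields in the Ward identities span the tangent space. So $\Phi$ is a constant multiple of the stated solution there.

The image of $\Phi(x,0|z)\,dx$ under $x\mapsto u=\operatorname{Im}x$ has density $cC_\pm|u|^{-1-p}$, where $c=2^{h_\infty-2h}\sqrt\pi\,\Gamma(h_\infty-\frac12)/\Gamma(h_\infty)$. Its Fourier transform at $1$ is
$$c\,\Gamma(-p)\big(e^{-i\pi p/2}C_++e^{i\pi p/2}C_-\big).$$
Since $p>-1$, the argument for (2.1) also applies to this image measure and identifies the transform with $\hat\Phi(\mu^0)$. By Theorem 1.2, $\hat\Phi(\mu^0)=\frac\gamma2\,2^{2-2h+\kappa/2}\langle\alpha\rangle_{-i\lambda}$.

◇ *The boundary three-point function.* For $p<0$ the first identity in (3.1) below holds on all of $E$. Its Fourier transform is
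$$\sum_{a=1,2}\big(\mu_a\partial_{\mu_a}^2+(1-p_a)\partial_{\mu_a}\big)\hat\Phi=0 .$$
On each half-plane $\pm\mu_\infty>0$, homogeneity gives $\hat\Phi=|\mu_\infty|^pF(\zeta)$ with $\zeta=-\mu_1/\mu_\infty$. Using $2p+1=p_1+p_2+p_\infty$ we get
$$\zeta(1-\zeta)F''+\big(1-p_1-(2-p_1-p_2)\zeta\big)F'+p(p_\infty-p)F=0 .$$
This is a hypergeometric equation. The exponents it gives for $\hat\Phi$ at $\mu_a=0$ are $0$ and $p_a$, for each $a\in\{1,2,\infty\}$. As such an equation is determined by its exponents, the three indices play symmetric roles, and it suffices to treat $c=\infty$, that is $0<\zeta<1$.

By Gauss' formula the denominator of $\mathcal F_{ac}$ equals $\frac{\Gamma(1+p_a)\Gamma(p_b)}{\Gamma(1+p)\Gamma(1+p-p_c)}$, which is finite and positive. So $\mathcal F_{1\infty}(\zeta)$ and $\mathcal F_{2\infty}(1-\zeta)$ form a basis of solutions, with endpoint values $(0,1)$ and $(1,0)$. By continuity of $\hat\Phi$, the coefficients of $F$ in this basis are $F(1)=H_{1\infty}$ and $F(0)=H_{2\infty}$. ∎

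## 3. Proof of the differential equations

Write $w_a=1-h_a$, $z_{ab}=z_a-z_b$, $x_{ab}=x_a-x_b$ and $\nu(f)=\int f(x)\Phi(x,0|z)\,dx$. Let
$$\mathcal K=\sum_{a\le N}(x_a^2\partial_{x_a}+2w_ax_a),\qquad \mathcal H_a=\sum_{b\ne a}\frac{x_{ab}^2\partial_{x_a}\partial_{x_b}+2x_{ab}(w_a\partial_{x_b}-w_b\partial_{x_a})-2w_aw_b}{z_{ab}} .$$
These are the transposes of $-\sum_{a\le N} D_a^+$ and $\sum_{b\ne a}\Omega_{ab}/z_{ab}$. We shall prove
$$\nu(\mathcal Kf)=0,\qquad \kappa\,\partial_{z_a}\nu(f)=\nu(\mathcal H_af)\tag{3.1}$$
for $f\in C_c^\infty(E^*)$, and for all $f\in C_c^\infty(E)$ when $p<0$. The derivative in $z$ is taken weakly. All estimates below are locally uniform in $z$.

### 3.1. Regularization

We first cut off near the insertions. Let $\eta_0$ be smooth with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. For small $\delta$ set
$$\eta(y)=\eta_0\Big(\frac1{\delta|y|}\Big)\prod_a\eta_0\Big(\frac{|y-z_a|}\delta\Big),\qquad\psi=\eta^2 .$$
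For a function $\chi$ that is bounded and continuous on the support of $\nabla\eta$, define
$$v_a^\delta=\int\psi\,\omega_a\lambda\,dL+\int\eta\,\omega_a\,dW,\qquad \Xi_\chi=\int\chi\,\psi'\lambda\,dL+2\int\chi\,\partial\eta\,dW .$$
Here $\psi'$ is the derivative along $\mathbb R$, and $\partial=\partial_y$.

Next we move the normalization of the field. Let $Y$ be the average of $X$ on $\{|y|=R\}$, where $R>1$. The substitution $t\mapsto te^{-\gamma Y/2}$ and Girsanov's theorem give the following.

> **(N)** The measure $\int t^{-1-p}\,\mathbb P(\phi+\frac2\gamma\ln t\in\cdot)\,dt$ changes only by a constant factor, independent of $z$, if $X$ and $|y|_+$ are replaced in (1.1) by $X-Y$ and $|y/R|_+$.

We apply this with $R=2/\delta$. Until the end of the first step of Section 3.3, we fix $t$ and absorb it into the field. Near the support of $\psi$ the field then has mean $-\gamma\sum w_a\ln|y-z_a|$ and covariance $-\ln|y-y'|-\ln|y-\bar y'|$, both up to additive constants.

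From now on $\phi_\epsilon$ is its convolution with a smooth radial probability density supported in $B(0,\epsilon)$. The mean is unchanged. The covariance is $\ell_\epsilon(y-y')+\ell_\epsilon(y-\bar y')$ plus a constant, where
$$\partial\ell_\epsilon(y)=-\frac{\theta_\epsilon(y)}{2y},\qquad \theta_\epsilon\text{ radial},\quad 0\le\theta_\epsilon\le1,\quad\theta_\epsilon(y)=1\text{ for }|y|\ge2\epsilon .$$
Put $\varrho=\exp(\frac\gamma2\phi_\epsilon-\frac{\gamma^2}4\ell_\epsilon(0))$, $A_\epsilon=\varrho^2d^2y$ on $\mathbb C$, and $L_\epsilon=\varrho\,dy$ on $\mathbb R$. Define $v^{\delta,\epsilon}$ and $\Xi^\epsilon_\chi$ from these measures, and let
$$S=\int_{\mathbb H}\psi|\beta|^2dA_\epsilon-i\int\psi\lambda\beta\,dL_\epsilon,\qquad F(\mu)=\mathbb E[e^{-S}],\qquad \mathbb E_S[\,\cdot\,]=\mathbb E[\,\cdot\;e^{-S}].$$
For $\epsilon>0$ all moments are finite, so we may differentiate under the expectation.

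Introduce two complex measures on $\mathbb C$:
$$\mathbf m=\psi\,\beta(\bar y)A_\epsilon-i\psi\lambda L_\epsilon,\qquad \mathbf m'=\partial\psi\,\beta(\bar y)A_\epsilon-i\psi'\lambda L_\epsilon .$$
Writing $\partial_a=\partial_{\mu_a}$, we have
$$\partial_aF=-\mathbb E_S\!\int\!\omega_a\,d\mathbf m,\qquad \partial_a\partial_bF=\mathbb E_S\Big[\int\!\omega_a\,d\mathbf m\int\!\omega_b\,d\mathbf m-\int_{\mathbb C}\!\omega_a(y)\omega_b(\bar y)\psi\,dA_\epsilon\Big].\tag{3.2}$$
Conditional Gaussianity also gives
$$\mathbb E_S\int\chi\,d\mathbf m'=-i\,\mathbb E\big[\Xi_\chi^\epsilon\,e^{i\mu\cdot v^{\delta,\epsilon}}\big].\tag{3.3}$$

### 3.2. Integration by parts

Let $\tau$ be holomorphic near the support of $\psi$. The integrals of $\partial(\tau\psi\beta(\bar y)\varrho^2)$ over $\mathbb C$ and of $(\tau\psi\lambda\varrho)'$ over $\mathbb R$ vanish. We have $\partial\varrho^2=\gamma\,\partial\phi_\epsilon\,\varrho^2$. Since $\phi_\epsilon$ is even under conjugation, we also have $\varrho'=\gamma\,\partial\phi_\epsilon\,\varrho$ on $\mathbb R$. Hence
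$$\int(\tau'+\gamma\tau\,\partial\phi_\epsilon)\,d\mathbf m+\int\tau\,d\mathbf m'=0 .$$
Gaussian integration by parts gives
$$\mathbb E_S\!\int\!\gamma\tau\,\partial\phi_\epsilon\,d\mathbf m=\frac2\kappa\,\mathbb E_S\Big[-\!\sum_bw_b\!\int\!\tau\omega_b\,d\mathbf m+\!\iint\!\frac{\theta_\epsilon(y-y')\tau(y)\beta(y')}{y-y'}d\mathbf m\,d\mathbf m-\!\int_{\mathbb C}\!\frac{\theta_\epsilon(y-\bar y)\tau(y)\beta(\bar y)}{y-\bar y}\psi\,dA_\epsilon\Big].$$
The three terms come from the mean of the field, from $e^{-S}$, and from $\varrho(y)^2$.

We symmetrize the second term under $y\leftrightarrow y'$ and the third under $y\leftrightarrow\bar y$. Both then involve the non-singular kernel
$$H(y,y')=\frac{\tau(y)\beta(y')-\tau(y')\beta(y)}{y-y'},$$
and we obtain
$$\mathbb E_S\Big[\int\!\Big(\kappa\tau'-2\tau\sum_bw_b\omega_b\Big)d\mathbf m+\kappa\!\int\!\tau\,d\mathbf m'+\iint\! H\,d\mathbf m\,d\mathbf m-\int_{\mathbb C}\! H(y,\bar y)\psi\,dA_\epsilon\Big]=\mathbb E_S[\mathcal E],\tag{3.4}$$
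where
$$\mathcal E=\iint(1-\theta_\epsilon(y-y'))H\,d\mathbf m\,d\mathbf m-\int_{\mathbb C}(1-\theta_\epsilon(y-\bar y))H(y,\bar y)\psi\,dA_\epsilon .$$

◇ *The choice $\tau=1$.* Here $H=\sum\mu_a\omega_a(y)\omega_a(y')$. By (3.2),
$$\sum_a(\mu_a\partial_a^2+2w_a\partial_a)F=-\kappa\,\mathbb E_S[\mathbf m'(\mathbb C)]+\mathbb E_S[\mathcal E].\tag{3.5}$$

◇ *The choice $\tau=\mu_a\omega_a$.* Put $\omega_{ab}=\omega_a-\omega_b=z_{ab}\omega_a\omega_b$ and $\partial_{ab}=\partial_a-\partial_b$. Now $H=-\sum_{b\ne a}\mu_a\mu_b\,\omega_{ab}(y)\omega_{ab}(y')/z_{ab}$, and (3.4) reads
$$-(\kappa+2w_a)\,\mathbb E_S\!\int\!\mu_a\omega_a^2\,d\mathbf m=\sum_{b\ne a}\frac{\mu_a\mu_b\partial_{ab}^2-2w_b\mu_a\partial_{ab}}{z_{ab}}F-\kappa\,\mathbb E_S\!\int\!\mu_a\omega_a\,d\mathbf m'+\mathbb E_S[\mathcal E].$$
The quantity $S$ depends on $z_a$ through $\beta$, through the mean of the field, and through $\psi$. With $B_a=B(z_a,4\delta)$, these three contributions give
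$$\kappa\,\partial_{z_a}S=\kappa\int\mu_a\omega_a^2\,d\mathbf m+2w_a\int\omega_a\beta\,d\mathbf m-\kappa\int_{B_a}\beta\,d\mathbf m' .$$
Moreover $\omega_a\beta=\mu_a\omega_a^2+\sum_{b\ne a}\mu_b\omega_{ab}/z_{ab}$ and $\kappa\,\partial_{z_a}\ln Z=-\sum_{b\neq a}2w_aw_b/z_{ab}$. Combining these identities,
$$\frac\kappa Z\,\partial_{z_a}(ZF)=\sum_{b\ne a}\frac{\mu_a\mu_b\partial_{ab}^2+2(w_a\mu_b-w_b\mu_a)\partial_{ab}-2w_aw_b}{z_{ab}}F+\kappa\sum_b\mu_b\,\mathbb E_S\!\int\!\chi_b\,d\mathbf m'+\mathbb E_S[\mathcal E].\tag{3.6}$$
Here $\chi_b=\omega_b1_{B_a}$ for $b\ne a$, and $\chi_a=-\omega_a1_{B_a^c}$. These functions are bounded on the support of $\nabla\eta$, uniformly in $\delta$.

### 3.3. Removing the cut-offs

◇ *The limit $\epsilon\to0$.* Write $f(x)=\int\hat f(\mu)e^{i\mu\cdot x}d\mu$, and integrate (3.5) and (3.6) against $\hat f$. We first show that the error terms disappear.

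Cover $\mathbb C$ by a grid of squares $B$ of side $2\epsilon$, with one row centered on $\mathbb R$, and set
$$\mathcal D_\epsilon=\max_B\int_B\psi\,dA_\epsilon+\int_{|\operatorname{Im}y|\le\epsilon}\psi\,dA_\epsilon+\sum_B\Big(\int_B\psi\,dL_\epsilon\Big)^2 .$$
On the support of $\psi$ we have $|H|\le C(1+|\mu|)^2$. So the double integral in $\mathcal E$ is at most $C(1+|\mu|)^2\sum_B|\mathbf m|(B)^2$. By Cauchy–Schwarz,
$$|\mathbf m|(B)^2\le2\int_B\psi\,dA_\epsilon\int_B\psi|\beta|^2dA_\epsilon+C\Big(\int_B\psi\,dL_\epsilon\Big)^2 .$$
It follows that $|\mathcal Ee^{-S}|\le C(1+|\mu|)^2\,\mathcal D_\epsilon\,e^{-\operatorname{Re}S/2}$.

The functions $\beta_\mu$ have no common zero in $\mathbb C$. Hence the quadratic form $\mu\mapsto\operatorname{Re}S$ has an eigenvalue at least $c\int\psi\,dA_\epsilon$. Integrating first along the corresponding eigenvector,
$$\int|\hat f|\;\mathbb E|\mathcal Ee^{-S}|\,d\mu\le C\,\mathbb E\Big[\mathcal D_\epsilon\Big(1+\int\psi\,dA_\epsilon\Big)^{-1/2}\Big].$$
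This tends to $0$ by Lemma A.5.

The same lemma shows that the conditional mean and covariance of $(v^{\delta,\epsilon},\Xi_\chi^\epsilon)$ converge in probability, and that $\Xi^\epsilon_\chi$ is uniformly integrable. Using (3.3) we get
$$\mathbb E[\mathcal Kf(v^\delta)]=\kappa\,\mathbb E[\Xi_1f(v^\delta)],$$
$$\kappa\,\partial_{z_a}\big(Z\,\mathbb E[f(v^\delta)]\big)=Z\,\mathbb E[\mathcal H_af(v^\delta)]-\kappa Z\sum_b\mathbb E[\Xi_{\chi_b}\partial_{x_b}f(v^\delta)].$$

◇ *The limit $\delta\to0$.* We integrate these identities against $t^{-1-p}dt$ and use (N) to return to the field (1.1). The bounds below show that the integrals converge absolutely. By (A.3), the terms without $\Xi$ converge to those of (3.1).

Let $K$ be the support of $f$. Each $\Xi_\chi$ is a sum of terms $\Xi$, one for each $a\in\{1,\dots,N,\infty\}$, whose conditional $L^2$ norm is at most $C\xi_a(\delta)$ in the notation of Appendix A.2. It remains to prove that
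$$\int_0^\infty t^{-1-p}J_\delta(t)\,dt\to0,\qquad J_\delta(t)=\mathbb E\big[|t\Xi|\,1_{tv^\delta\in K}\big].$$
Lemma A.4(ii) gives $J_\delta(t)\le C\delta^e\min(t^{q'},t^{1-N})$ for $0<q'<1\wedge p_a$, with some $e>0$. If $p<1$, we can take $q'>p$ and we are done.

If $p\ge1$, take $q\in(p,p_*)$, with $q<p_\infty$ unless $h_\infty=1$. Since $K\subset E^*$, on the event $tv^\delta\in K$ we have $t\max_{b,b'}|v_b^\delta-v_{b'}^\delta|\ge c$. Conditioning on $\phi$ and using Lemma A.3(iii),
$$J_\delta(t)\le Ct^q\,\mathbb E[\xi_a(\delta)\,\mathcal N^{q-1}]\le Ct^q .$$
Dominated convergence now completes the proof of (3.1).

### 3.4. End of the proof of Theorem 1.4

The KZ equations follow from (3.1), because $\mathcal H_a$ commutes with translations by $\mathbb R\mathbf 1$.

For the Ward identities take $f\in C_c^\infty(E^*\times\mathbb R)$ and put $G(u)=\nu(f(\cdot+u\mathbf 1,u))$. Scaling in $t$ gives $\nu(\sum x_a\partial_{x_a}\varphi)=p\,\nu(\varphi)$ for every test function $\varphi$. Also $p+\sum_{a\le N}w_a+w_\infty=1$. With $\nu\circ\mathcal K=0$, the three identities tested against $f$ reduce to $\int(u^jG(u))'\,du=0$ for $j=0,1,2$, which holds.

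Suppose now that there are only bulk insertions. The flow $x\mapsto x/(1-sx)$ is complete on the set where no $x_a$ is real, and this set has full measure. So $\Phi(\cdot,0|z)$ is covariant under every $g\in PSL_2(\mathbb R)$ fixing $0$. Composing with translations,
$$\Phi(x,x_\infty|z)=g'(x_\infty)\prod_a|g'(x_a)|^{h_a}\,\Phi(gx,gx_\infty|z)$$
for every $g$ with $gx_\infty\ne\infty$. Integration over $x_\infty$ gives (1.8) for $g_1$.

Consequently $\sum_{b\le N}\Omega_{ab}\Phi(x|z)=0$, where $\Omega_{aa}=2\kappa\Delta_{h_a}$. Integrate the KZ equations over $x_\infty$, multiply by $z_a^j$ and sum over $a$. This gives
$$\sum_a\big(z_a^j\partial_{z_a}+j\Delta_{h_a}z_a^{j-1}\big)\Phi(x|z)=0,\qquad j=0,1,2 .$$
These vector fields are complete and $\Phi$ is weakly continuous in $z$, so (1.8) holds for $g_2$. ∎

## Appendix A. Proof of the lemmas on GMC

### A.1. Results from the literature

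We use Girsanov's theorem, Kahane's convexity inequality and the following facts about the measures of $X$.

- For a bounded set $B$, the variables $A(B)^{1/2}$ and $L(B)$ have moments of every positive order less than $\kappa$. See [RV], and [Hu] for the area up to the boundary.
- If $B$ is a ball, $A(B)$ has all negative moments. The measures have no atoms [RV].
- The mollified measures converge in probability on $\mathbb R$ and on compact subsets of $\mathbb H$ [Be], and $L_\epsilon(B)$ is bounded in $L^q$ for $q<\kappa$ [RV].

**Theorem A.1** ([Re], [ARS, Theorem 1.2]). *Let $0<p<\kappa$ and $\alpha=Q-\frac{\gamma p}2$. Let $A',L'$ be the total area and length of $X-\alpha\ln|1+y^2|-\gamma p\ln|y|_+$. Then*
$$\mathbb E[L'^p]=\Big(\frac{\pi\,2^{(p-1)/\kappa}}{\Gamma(1-1/\kappa)}\Big)^p\,\Gamma(1-p/\kappa).\tag{A.1}$$
*Under the law weighted by $L'^p$, the variable $L'^2/(4\sin(\pi/\kappa)A')$ has the standard Gamma law of shape $p$.*

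Let $0<q<1$ and $\mathcal Z_s=\frac\gamma2B_{2s}-qs/\kappa$, where $B$ is a standard Brownian motion. Let $(\mathcal B_s)_{s\in\mathbb R}$ consist of two independent copies of $\mathcal Z$ conditioned to stay negative, one for each direction of time. Williams' decomposition [Wi] says the following. The maximum of $\mathcal Z$ is exponential with parameter $q$. Given that it equals $m$, the path has drift $+q/\kappa$ until the time $T_m$ at which it hits $m$. The process $\mathcal Z_{T_m+s}-m$ then has the law of $\mathcal B$ started from its earliest visit to $-m$.

The lateral field is $X$ minus its averages on circles centered at $0$, read in logarithmic coordinates on the strip $\mathbb R\times(0,\pi)$. It is stationary, mixing, and independent of these averages. Let $A_*,L_+,L_-$ be the area and the two boundary lengths of the lateral field plus $\frac2\gamma\mathcal B$. This is the two-pointed quantum disk with radial maximum $0$.

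**Theorem A.2** ([ARSZ]). *Let $\alpha=Q-\frac{\gamma q}2$ and $\mu_\pm=\cos(\pi\gamma\sigma_\pm)/\sqrt{\sin(\pi/\kappa)}>0$. There is a real constant $c=c(\gamma,q)$ such that*
$$\int_0^\infty\frac{dt}{t^{1+q}}\,\mathbb E\big[e^{-t^2A_*-t\mu_+L_+-t\mu_-L_-}-1\big]=c\prod_{\varepsilon,\varepsilon'=\pm1}S_{\frac\gamma2}\big(\tfrac\alpha2+\varepsilon\sigma_++\varepsilon'\sigma_-\big)^{-1}.$$

The double sine function $S_{\gamma/2}$ is holomorphic and non-zero on $0<\operatorname{Re}x<Q$, and real on $(0,Q)$. It satisfies $S_{\gamma/2}(x+\frac2\gamma)=2\sin(\frac{2\pi x}\gamma)S_{\gamma/2}(x)$. By analyticity and continuity, the identity extends to $|\operatorname{Re}\sigma_\pm|\le\frac1{2\gamma}$.

### A.2. Estimates near the insertions

Fix $\delta_0$ small. For $\delta\le\delta_0$ and $a\le N$ let
$$\mathcal A_a=\{\delta\le|y-z_a|\le4\delta\},\qquad \mathcal A_a^-=\{2\delta\le|y-z_a|\le4\delta\},$$
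$$\xi_a(\delta)=\delta^{-1}\big(A(\mathcal A_a)^{1/2}+L(\mathcal A_a)\big),\qquad \xi_a^-(\delta)=\delta^{-1}A(\mathcal A_a^-)^{1/2}.$$
For $a=\infty$, replace $|y-z_a|$ by $1/|y|$ and the prefactor $\delta^{-1}$ by $\delta$.

Let $\mathcal O=B(0,1/\delta_0)\setminus\bigcup B(z_a,\delta_0)$, $\xi_0=A(\mathcal O)^{1/2}+L(\mathcal O)$ and $\delta_j=2^{-j}\delta_0$. Put
$$\mathcal N=\xi_0+\sum_{j\ge0}\Big(\sum_{a\le N}\xi_a(\delta_j)+\delta_j\xi_\infty(\delta_j)\Big),\qquad\Lambda=\inf_{|\mu|=1}\int_{\mathcal O\cap\mathbb H}|\beta_\mu|^2dA .$$
Since $\omega_a-\omega_b=O(|y|^{-2})$ at infinity, the differences $v_a^\delta-v_b^\delta$ have conditional $L^2$ norm at most $C\mathcal N$.

**Lemma A.3.** *Let $e_a(q)=\frac q\kappa(2h_a-1)(1-q/p_a)$.*

*(i) For $0\le q_1<\kappa$ and $q_2\ge0$, we have $\mathbb E[\xi_a(\delta)^{q_1}\xi_a^-(\delta)^{-q_2}]\le C\delta^{e_a(q_1-q_2)}$.*

*(ii) $\mathbb E[\mathcal N^q]<\infty$ for $0<q<p_*$, and $\Lambda$ has all negative moments.*

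*(iii) Let $1<q<p_*$. Then $\sup_\delta\mathbb E[\xi_a(\delta)\mathcal N^{q-1}]<\infty$ if $q<p_a$, and also if $a=\infty$ and $h_\infty=1$.*

*Proof.* (i) Let $Y$ be the average of $X$ on $\{|y-z_a|=\delta\}$, or on $\{|y|=1/\delta\}$ if $a=\infty$. Its variance is $2\ln\frac1\delta+O(1)$ at a boundary point and $\ln\frac1\delta+O(1)$ at a bulk point. So $M_a(\delta)=\delta^{(2h_a-1)/\kappa}e^{\gamma Y/2}$ satisfies $\mathbb E[M_a(\delta)^q]\asymp\delta^{e_a(q)}$.

By scaling, $\xi_a/M_a$ and $\xi_a^-/M_a$ are comparable to the corresponding quantities at unit scale for the rescaled field $X-Y$. At a boundary point this field has the law of $X$. At a bulk point its covariance is $-\ln|y-y'|+O(1)$, and Kahane's inequality applies. Thus $\xi_a/M_a$ has bounded moments of order less than $\kappa$, and $\xi_a^-/M_a$ has bounded negative moments.

Weighting by a power of $M_a$ shifts $X-Y$ by a function that is uniformly bounded on the annulus. Hölder's inequality then gives (i).

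(ii) For $0<q<p_*$ we have $e_a(q)>0$ if $a\le N$, and $q+e_\infty(q)>0$. So the terms of $\mathcal N$ decay geometrically in $L^q$.

Take $N$ disjoint closed balls in $\mathcal O\cap\mathbb H$. Each $\beta_\mu$ with $\mu\neq0$ has at most $N-1$ zeros. By compactness, there is $c>0$ such that for $|\mu|=1$ we have $|\beta_\mu|\ge c$ on one of the balls. Hence $\Lambda$ is at least $c^2$ times the smallest of their areas.

(iii) The first case is Hölder's inequality. In the second, $\mathbb E[\xi_\infty(\delta)]\le C$, so it suffices to obtain geometric bounds for the terms of $\mathcal N$ one at a time.

Weighting by $M_\infty(\delta)M_b(\delta_j)^{q-1}$ shifts both rescaled fields by bounded functions. So, as in (i),
$$\mathbb E[\xi_\infty(\delta)\,\xi_b(\delta_j)^{q-1}]\le C\,\mathbb E[M_\infty(\delta)M_b(\delta_j)^{q-1}].$$
For $b\le N$ the two circle averages have bounded covariance, which gives $C\delta_j^{e_b(q-1)}$. For $b=\infty$ their covariance is at most $2\ln(1/\delta_j)$. After including the factor $\delta_j^{q-1}$, this gives $C\delta_j^{(q-1)(1-q/\kappa)}$. Both exponents are positive. The term $\xi_0$ is treated in the same way, with $M_b$ replaced by $1$. ∎

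By (i), $\sum_j\xi_a(\delta_j)<\infty$ almost surely for every $a$. So (1.2) converges, and $v^\delta\to v$ in probability, locally uniformly in $z$. In particular the law of $v$ is continuous in $z$. It has a density because $\Lambda>0$. We write $v^0=v$.

**Lemma A.4.** *Let $K\subset E$ be compact and $0\le\delta\le\delta_0/2$.*

*(i) $\mathbb P(tv^\delta\in K+\mathbb R\mathbf 1)\le Ct^{1-N}$. If $K\subset E^*$, this probability is also at most $Ct^q$ for $0<q<p_*$.*

*(ii) Let $\delta\le\delta'\le\delta_0$. Suppose that, given $\phi$, the pair $(\Xi,v^\delta)$ is Gaussian and $\Xi$ has $L^2$ norm at most $C\xi_a(\delta')$. For $0<q'\le q\le1$ with $q'<p_a$, there is $e>0$ such that*
$$\mathbb E\big[|t\Xi|^q\,1_{tv^\delta\in K}\big]\le C\delta'^{\,e}\min(t^{q'},t^{q-N}).$$
*If $a\ne\infty$, the same holds with $K+\mathbb R\mathbf 1$ and $N-1$ in place of $K$ and $N$.*

*Proof.* Condition on $\phi$, and view $v^\delta$ in $E$ or in $E/\mathbb R\mathbf 1$, of dimension $d$. The eigenvalues $\sigma_i^2$ of its covariance are at least $c\Lambda$. In the cases of (ii) the largest is at least $c\,\xi_a^-(\delta')^2$, because $\psi=1$ on $\mathcal A_a^-$.

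The event considered confines the $i$-th standardized coordinate $\mathcal G_i$ to an interval of length $C/(t\sigma_i)$. Given these coordinates, the mean of $|\Xi|^q$ is at most $C\|\Xi\|_2^q\prod(1+|\mathcal G_i|)$. Hence, for $0\le\theta\le1$, the conditional expectation is at most
$$C\|t\Xi\|_2^q\prod_i\min\Big(1,\frac1{t\sigma_i}\Big)\le C\|t\Xi\|_2^q\,(t\xi_a^-)^{-\theta}\min\big(1,(t^2\Lambda)^{-\frac{d-\theta}2}\big).\tag{A.2}$$
For (ii), take $\theta=q-q'$ and use Lemma A.3 and Hölder's inequality with an exponent close to $1$. The first bound in (i) is the case $q=\theta=0$. The second is Markov's inequality for $\max|v_a^\delta-v_b^\delta|$. ∎

Since $1-N<p<p_*$, part (i) shows that $\Phi$ and its integral over $x_\infty$ are locally integrable on $E^*$, and on $E$ if $p<0$. By dominated convergence they are weakly continuous in $z$, and for the corresponding test functions
$$Z\int_0^\infty t^{-1-p}\,\mathbb E[f(tv^\delta)]\,dt\ \xrightarrow[\delta\to0]{}\ \nu(f).\tag{A.3}$$

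### A.3. The diagonal terms

**Lemma A.5.** *In the setting of Section 3.1, let $\Sigma$ be the support of $\psi$, and let $1<q<2\wedge\kappa$. Then $A_\epsilon(\Sigma)^{1/2}+L_\epsilon(\Sigma)$ is bounded in $L^q$. The measures $A_\epsilon,L_\epsilon$ converge in probability against continuous functions supported in $\Sigma$. Moreover*
$$\mathbb E\Big[\mathcal D_\epsilon\Big(1+\int\psi\,dA_\epsilon\Big)^{-1/2}\Big]\to0 .$$

*Proof.* Put $\zeta=1+(q-1)(1-q/\kappa)>1$. Let $B$ be the intersection of $\Sigma$ with a square of side $s$ on which $|\operatorname{Im}y|+\epsilon\asymp s$. Let $Y$ be the average of the Gaussian field on a circle of radius $s$ around the nearest real point.

The variance of $Y$ and its covariance with $\phi_\epsilon(y)$, for $y\in B$, equal $2\ln\frac1s+O(1)$. Also $\mathbb E[\varrho(y)^2]\le Cs^{-\gamma^2/2}$. By Hölder's inequality,
$$\mathbb E[A_\epsilon(B)^{q/2}]\le\mathbb E\big[A_\epsilon(B)e^{-\gamma(1-\frac q2)Y}\big]^{\frac q2}\,\mathbb E\big[e^{\frac{\gamma q}2Y}\big]^{1-\frac q2}\le Cs^\zeta .$$
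There are $O(1/s)$ such squares at each dyadic scale. By subadditivity,
$$\mathbb E\big[A_\epsilon(\Sigma\cap\{|\operatorname{Im}y|\le s\})^{q/2}\big]\le Cs^{\zeta-1},\qquad s\ge\epsilon .$$
This gives the moment bound and extends the convergence up to $\mathbb R$.

The first two terms of $\mathcal D_\epsilon$ tend to $0$ in probability, by this bound and the absence of atoms. Each is at most $\int\psi\,dA_\epsilon$, so they are uniformly integrable after division by $(1+\int\psi\,dA_\epsilon)^{1/2}$.

For the third term, let $B$ be one of the $O(1/\epsilon)$ grid squares meeting $\Sigma\cap\mathbb R$. Put $M_B=\epsilon\sup_B\varrho$, $m_B=\epsilon\inf_B\varrho$ and $\psi_B=\inf_B\psi$. Then $\sup_B\psi\le2\psi_B+C\epsilon^2$ and $\int\psi\,dA_\epsilon\ge\psi_Bm_B^2$. Therefore
$$\Big(\int_B\psi\,dL_\epsilon\Big)^2\Big(1+\int\psi\,dA_\epsilon\Big)^{-1/2}\le CM_B^2m_B^{q-2}+C\epsilon^4M_B^2 .$$
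The oscillation of $\phi_\epsilon$ on $B$ has Gaussian tails, uniformly in $\epsilon$. By Hölder's inequality the two terms have mean at most $\epsilon^{\zeta-o(1)}$ and $C\epsilon^4$. Summing over $B$ finishes the proof. ∎

### A.4. Computation of the monodromy

We prove Theorem 1.5. The use of Williams' decomposition for tails of GMC follows [KRV2, RZ]. Write $q_0=p_\infty\in(0,1)$, and note that $0<q_0-p<N/2\le N-1$. Fix a non-negative, non-zero $f\in C_c^\infty(E^*)$, and put
$$F(u)=\int f(x)\Phi(x,u|z)\,dx,\qquad \bar f(x)=\int f(x+u\mathbf 1)\,du .$$

◇ *Existence of the limits.* For $u>0$ and small $s>0$, the flow $x\mapsto x/(1+sx)$ keeps $u$ and the support of $f$ finite. The Ward identities give
$$F(u)=(1+su)^{-2h_\infty}\tilde F\big(u/(1+su)\big),$$
where $\tilde F$ is the continuous function attached to the transported test function. The same holds for $u<0$ and $s<0$. So the limits $F_\pm=\lim_{u\to\pm\infty}|u|^{1+q_0}F(u)$ exist, and
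$$F_\pm=\lim_{q\uparrow q_0}(q_0-q)\int u_\pm^q\,F(u)\,du .$$

◇ *Reduction to the region near infinity.* By (N) we normalize the field on the circle of radius $R=1/\delta_0$. The estimates of Appendix A.2 are unaffected. Write $v=V\mathbf 1+v'$, where
$$V=\int_{|y|>R}\frac{\lambda\,dL+dW}{y}\in\mathbb R .$$
If $f(u\mathbf 1+tv)\ne0$ and $0<q\le q_0$, then $|u_\pm^q-(tV)_\mp^q|\le C+|tv_1'|^{q_0}$. We claim that
$$\int t^{-1-p}\,\mathbb E\big[(1+|tv_1'|^{q_0})\bar f(tv)\big]\,dt<\infty .$$
The constant term is covered by Lemma A.4(i). The contributions to $v_1'$ of the dyadic annuli around $z_1$ are summable by Lemma A.4(ii), applied with $q=q_0$ and $q'>p$. The remainder of $v_1'$ has conditional $L^2$ norm at most $C(\xi_0+\sum_{a,j}\delta_j\xi_a(\delta_j))$, which has finite mean by Lemma A.3(i). By (A.2) with $\theta=0$ it contributes $O(\min(t^{q_0},t^{q_0+1-N}))$. This proves the claim.

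Hence, up to a common positive factor,
$$F_\pm=\lim_{q\uparrow q_0}(q_0-q)\,\mathbb E[G_q(v')V_\mp^q],\qquad G_q(x)=\int_0^\infty t^{q-p-1}\bar f(tx)\,dt .\tag{A.4}$$
The function $G_q$ is continuous on $E^*$ and bounded by $C(\max|x_a-x_b|)^{p-q}$.

◇ *Factorization.* Use the coordinate $|y|=Re^s$. On $\{s>0\}$, the measures $|y|^{-2}A$ and $|y|^{-1}L$ are those of the lateral field plus $\frac2\gamma\mathcal Z_s$ plus a deterministic function that converges as $s\to\infty$. Here $\mathcal Z$ has parameter $q_0$ and is independent of the rest of the field.

Condition on $\max\mathcal Z=m$. We claim that, as $m\to\infty$, the pair $(v',e^{-m}V)$ converges in law to an independent pair $(v^*,c\rho)$. Here $c>0$, the vector $v^*$ is defined like $v'$ with the drift of $\mathcal Z$ reversed, and
$$\rho=\lambda_+L_+-\lambda_-L_-+\sqrt{2A_*}\,\mathcal G,$$
where $\lambda_\pm$ corresponds to $r_\pm$ and $\mathcal G$ is an independent standard Gaussian.

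To see this, fix $T$. Keep only the region $s\le T$ in $v'$, and only the region $|s-T_m|\le T$ in $V$. The discarded parts tend to $0$ in probability as $T\to\infty$, uniformly in $m$.

- For $v'$, the kernel carries an extra factor $e^{-s}$, while $\mathcal Z$ stays below the running maximum of a Brownian motion with drift $q_0/\kappa<1$.
- For $e^{-m}V$, we have $\sum_{j\in\mathbb Z}\mathbb E[\exp\sup_{[j,j+1]}\mathcal B]<\infty$. This also shows that $e^{-m}V$ is bounded in $L^1$.

For fixed $T$ the two regions become independent as $m\to\infty$. Their white noises are independent, the strong Markov property applies when $\mathcal Z$ hits $m/2$, and the lateral field is mixing. The claim follows.

Since $q_0-p<N-1$, for small $\varepsilon>0$ the conditional $L^{1+2\varepsilon}$ norm of $G_q(v')$ given $\phi$ is at most $C\Lambda^{(p-q)/2}$. The variable $\Lambda$ is independent of $\mathcal Z$ and has all negative moments. As $V$ is conditionally Gaussian and $q_0<1$, Hölder's inequality bounds $G_q(v')|e^{-m}V|^q$ in $L^{1+\varepsilon}$, uniformly in $m$ and in $q$ near $q_0$. So (A.4) equals
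$$\lim_{q\uparrow q_0}q_0\!\int_0^\infty\!(q_0-q)e^{-(q_0-q)m}\,\mathbb E\big[G_q(v')(e^{-m}V)_\mp^q\,\big|\,m\big]dm=q_0c^{q_0}\,\mathbb E[G_{q_0}(v^*)]\;\mathbb E[\rho_\mp^{q_0}].$$
Both expectations are positive. Thus $F_-/F_+=m_+/m_-$, where $m_\pm=\mathbb E[\rho_\pm^{q_0}]$.

◇ *The ratio.* We have
$$\int_0^\infty t^{-1-q_0}\,\mathbb E[e^{it\rho}-1]\,dt=\Gamma(-q_0)\big(e^{-\frac{i\pi q_0}2}m_++e^{\frac{i\pi q_0}2}m_-\big).\tag{A.5}$$
The left side is given by Theorem A.2 with $\mu_\pm=\mp i\lambda_\pm$, that is $\pi\gamma\sigma_\pm=\pm\frac\pi2+ir_\pm$. Since $\sigma_++\sigma_-$ is imaginary, two of the four double sine factors are complex conjugates.

Put $\zeta=\frac\gamma4(1-q_0)+i\frac{r_+-r_-}{\pi\gamma}$ and $\vartheta=\frac\kappa2(r_+-r_-)$. The product of the other two factors is
$$S_{\frac\gamma2}\big(\zeta+\tfrac2\gamma\big)\,S_{\frac\gamma2}(\bar\zeta)=2\cos\big(\tfrac{\pi q_0}2-i\vartheta\big)\,|S_{\frac\gamma2}(\zeta)|^2 .$$
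So (A.5) is a real multiple of
$$2\cos\big(\tfrac{\pi q_0}2+i\vartheta\big)=e^{-\frac{i\pi q_0}2}e^{\vartheta}+e^{\frac{i\pi q_0}2}e^{-\vartheta}.$$
The numbers $e^{\pm i\pi q_0/2}$ are linearly independent over $\mathbb R$. Hence $m_+/m_-=e^{2\vartheta}=e^{(k-2)(r_+-r_-)}$. ∎
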